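# Aligning a Random Graph with an Arbitrary Graph in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study graph alignment when only one of the two graphs, or only their common part, is random. For almost every graph $G_1$ on $n$ vertices and for every graph $G_2$, which may depend on $G_1$, we approximate the best alignment within $\varepsilon n^2$ edges in time $n^{O(\varepsilon^{-2}\log(1/\varepsilon))}$. This is a polynomial-time approximation scheme, whereas the classical algorithm of Arora, Frieze and Kaplan needs quasi-polynomial time. It follows from a list decoding theorem: a bounded number of candidates per vertex captures all well-correlated alignments at once.

We apply the method to the partially correlated Erdős–Rényi and Gaussian Wigner models, with $m$ common vertices and correlation $\rho$. At constant edge density, we achieve exact recovery in time $n^{O(\rho^{-2}\log(2n/(m\rho)))}$ whenever $m\gtrsim\rho^{-2}\log n$. The time is polynomial for every constant overlap fraction and every constant correlation. If all edges outside the common part are adversarial in both graphs, we still find short candidate lists. The proofs combine semidefinite programs on sparse supports with an inequality of Johnson type.

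**Keywords:** graph alignment, quadratic assignment, partially correlated graphs, list decoding, semidefinite programming

## 1 Introduction

Graph alignment asks for a correspondence between the vertices of two networks under which their edges agree as much as possible. Most efficient algorithms with guarantees assume that both networks are random, share all their vertices, and differ by independent noise. Real networks share only some vertices, and their differences need not be random. We ask how much of this model an efficient algorithm needs.

**Definition 1 (Weighted graphs).** A *weighted graph* is a symmetric $n\times n$ matrix with zero diagonal and entries in $[-1,1]$. It is *random* if the entries above the diagonal are independent and have mean zero.

**Definition 2 (Alignments).** A *pair* is an element $z=(u,a)$ of $[n]^2$, with *row* $u$ and *column* $a$. An *alignment* is a set of pairs with distinct rows and distinct columns, that is, a partial injection. Let $\mathcal S_{n,m}$ be the set of alignments of size $m$. For weighted graphs $A,B$ and pairs $z=(u,a)$, $z'=(v,b)$, put
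$$w(z,z')=A_{uv}B_{ab},\qquad d_\pi(z)=\sum_{z'\in\pi}w(z,z'),\qquad s(\pi)=\sum_{z\in\pi}d_\pi(z).$$
We call $s(\pi)$ the *score* of $\pi$.

For example, let $G_1\sim\mathcal G(n,p)$. Let $A$ be its adjacency matrix minus $p$ off the diagonal, and let $B$ be the adjacency matrix of a graph $G_2$. For a permutation $\pi$, the score is twice the number of common edges, up to a term that does not depend on $\pi$.

Huang, Song and Yang [HSY24] introduced the following model of networks that overlap only in part.

**Definition 3 (Partially correlated graphs).** Fix $\pi^*\in\mathcal S_{n,m}$, with domain $S^*$ and range $T^*$. Both $G_1$ and $G_2$ have law $\mathcal G(n,p)$. For distinct $u,v\in S^*$, the indicators of $uv$ in $G_1$ and of $\pi^*(u)\pi^*(v)$ in $G_2$ have correlation $\rho$. There is no other dependence. The Gaussian Wigner version uses standard normal edge weights instead.

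We also consider a version in which only the common part is random.

**Definition 4 (Adversarial surroundings).** Draw $G_1[S^*]$ and $G_2[T^*]$ as in Definition 3. An adversary who sees them and $\pi^*$ then chooses all remaining edges of both graphs.

The closest known results are the following.

- *Arbitrary graphs.* The maximum score can be approximated within $\varepsilon n^2$ in time $n^{O(\varepsilon^{-2}\log n)}$ [AFK02].
- *Fully correlated graphs.* For $m=n$ and polynomial average degree, Ding and Li [DL22, DL23] recover $\pi^*$ in polynomial time at every constant correlation.
- *Adversarial corruption.* In the Gaussian model, Li [Li24] tolerates an adversarial principal submatrix on $o(n/\log^{20}n)$ vertices.
- *Partially correlated graphs.* For fixed $p$, the information-theoretic threshold is $m\asymp\rho^{-2}\log n$ [HSY24]. The estimator there is an exhaustive search, and efficient algorithms are posed as an open problem.

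### 1.1 Main Results

Throughout, $c$ and $C$ are positive constants that may change from line to line. They are absolute in Theorems 1 and 2, and depend only on $p$ in Theorems 3 and 4.

**Theorem 1 (Approximation scheme).** *There is a randomized algorithm with the following property. Let $n^{-c}\le\varepsilon\le1/2$, and let $A$ be a random weighted graph. With probability $1-o(1)$ over $A$, for every weighted graph $B$ and every $m\le n$, the algorithm runs in time $n^{C\varepsilon^{-2}\log(1/\varepsilon)}$ and, with probability at least $1-1/n$, returns $\hat\pi\in\mathcal S_{n,m}$ such that*
$$s(\hat\pi)\ge\max_{\pi\in\mathcal S_{n,m}}s(\pi)-\varepsilon n^2 .$$

The graph $B$ is chosen after $A$, and nothing is assumed about it. In particular, the maximum edge overlap and the edit distance between $\mathcal G(n,p)$ and an arbitrary graph have additive polynomial-time approximation schemes.

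Theorem 1 rests on the next result. The *width* of a set $\mathcal L\subseteq[n]^2$ is the largest number of its pairs in one row or one column.

**Theorem 2 (List decoding).** *There is a deterministic algorithm with the following property. Let $\theta,\rho\in(0,1]$ satisfy $\theta\rho\ge n^{-c}$, and let $A$ be a random weighted graph. With probability $1-o(1)$ over $A$, for every weighted graph $B$, the algorithm runs in time $n^{C\rho^{-2}\log(2/(\theta\rho))}$ and returns a set $\mathcal L$ of width at most $(2/(\theta\rho))^C$ such that*
$$|s(\pi)|<\rho|\pi|^2\quad\text{for every alignment $\pi$ with $\pi\cap\mathcal L=\emptyset$ and $|\pi|\ge\theta n$.}$$

To illustrate, take $G_1\sim\mathcal G(n,1/2)$, encoded by $\pm1$, and fix $\varepsilon>0$. Let an adversary relabel $G_1$ by $\pi^*$ and flip any $(\frac12-\varepsilon)\binom n2$ vertex pairs. Then $s(\pi^*)\ge2\varepsilon n(n-1)$. Theorem 2 with $\theta=\rho=\varepsilon$ gives $s(\pi^*\setminus\mathcal L)\le\varepsilon n^2$. Removing one pair changes the score by at most $2n$, so $\mathcal L$ contains at least $\varepsilon n/3$ true pairs. The fraction $\frac12$ is optimal, since $(\frac12+o(1))\binom n2$ flips suffice to produce an independent graph.

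In the next two theorems, $p\in(0,1/2]$ is fixed, $\rho\in(0,1]$, and $\theta=m/n$. The parameters are known to the algorithm.

**Theorem 3 (Exact recovery).** *In the model of Definition 3, suppose $m\ge C\rho^{-2}\log n$. A randomized algorithm running in time*
$$n^{C\rho^{-2}\log(2/(\theta\rho))}$$
*returns $\pi^*$ with probability $1-o(1)$. The same holds in the Gaussian Wigner model.*

By [HSY24], the condition on $m$ is necessary up to a constant factor in the Erdős–Rényi model. The same is true in the Gaussian model when $\rho$ is bounded away from one.

**Theorem 4 (Adversarial surroundings).** *In the model of Definition 4, let $0<\varepsilon\le1/2$ and $\varepsilon\theta\rho\ge n^{-c}$. There is a deterministic algorithm running in time $n^{C\rho^{-2}\log(1/(\varepsilon\theta\rho))}$ that returns a set $\mathcal L$ of width at most $(\varepsilon\theta\rho)^{-C}$. With probability $1-o(1)$, for every choice of the adversary, $|\pi^*\setminus\mathcal L|\le\varepsilon m$.*

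Lists are unavoidable here, because the adversary can make $G_2$ contain $\lfloor1/\theta\rfloor$ interchangeable copies of $G_2[T^*]$.

### 1.2 Interpretation of the Running Times

Suppose we guess $K$ correct pairs, called *seeds*. A pair that belongs to the alignment agrees with the seeds more often than chance. Only an $e^{-\Omega(\rho^2K)}$ fraction of the other pairs do so. Isolating the correct pairs in this way takes $K\asymp\rho^{-2}\log n$ seeds, which is the source of quasi-polynomial running times.

We show that it is enough to reduce the candidates to a small constant fraction $\delta$ of all pairs. A semidefinite relaxation replaces permutation matrices by a much larger family of matrices, and in general this family is rich enough to fit noise. A matrix with $\delta n^2$ nonzero entries, however, is described to constant accuracy by $O(\delta\log(1/\delta)\,n^2)$ bits. This is far less than the randomness in $A$. As a result, unrelated sparse solutions map $A$ to nearly orthogonal matrices, and no single $B$ can correlate with many of them.

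Taking $\delta$ polynomial in $\theta\rho$ requires $K\asymp\rho^{-2}\log(2/(\theta\rho))$ seeds. For constant $\rho$, the time in Theorem 3 is therefore $n^{O(\log(2/\theta))}$. It moves from polynomial at $m=\Omega(n)$ to $n^{O(\log n)}$ at $m=n^{1-\Omega(1)}$.

**Remark 1.** For $m\le n^{1/2-\Omega(1)}$, any improvement to $n^{o(\log n)}$ would give the same improvement for planted clique. Given a planted clique instance $G$, draw $G_1\sim\mathcal G(n,1/2)$. Let $G_2$ agree with $G_1$ exactly on the edges of $G$, and relabel $G_2$ at random. This is Definition 3 with $\rho=1$, and $S^*$ is the clique.

### 1.3 Related Work

**Statistical limits.** Sharp recovery thresholds for $m=n$ appear in [WXY22, DD23]. Huang and Yang [HY26] find the sharp detection threshold for sampled subgraphs. Ameen and Hajek [AH24] study the statistical limits of alignment with corrupted vertices.

**Efficient algorithms.** Subgraph counts give a quasi-polynomial algorithm at small correlation [BCL+19] and a polynomial one above Otter's threshold [MWXY23]. The algorithms of [DL22, DL23] enumerate a constant number of seeds, as ours does, and then run an iteration whose analysis uses the joint law of both graphs. Huang, Jiao, Li and Li [HJLL26] reach every constant correlation for high-dimensional geometric graphs. Unlike ours, several of these results cover sparse graphs. We know of no earlier polynomial-time scheme that allows one graph to be arbitrary.

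**Computational hardness.** There is low-degree evidence that detection becomes hard as $\rho\to0$ [DDL23], and that finding a planted random subgraph is hard for $m\le n^{1-\Omega(1)}$ [BJRZ24]. Worst-case hardness of robust graph isomorphism is studied in [OWWZ14].

**Sources of the method.** Our relaxation is a standard one for quadratic assignment [ZKRW98]. Forcing solutions to spread out is a familiar device in list-decodable estimation [KKK19, RY20, BKS23]. Gaussian sampling followed by truncation of singular values comes from work on the noncommutative Grothendieck inequality [Haa85, NRV14]. The linear program and the rounding in Section 3.2 follow [AFK02]. The new ingredient is Lemma 1, together with its use on supports defined by seeds.

### 1.4 Notations

We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_F$ for the Frobenius norm, and $\langle X,Y\rangle=\operatorname{tr}(X^\top Y)$. We put $\|X\|_4^4=\operatorname{tr}(X^\top X)^2$. The principal submatrix of $A$ on $S$ is $A[S]$. Logarithms are natural, and $n$ is sufficiently large. The absolute constant $C_0$ is the one in Lemma 6.

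## 2 Semidefinite relaxations on sparse supports

Let $M$ be a symmetric matrix indexed by pairs. Write $x_z=M_{zz}$, and let $r_u=\sum_a x_{(u,a)}$ be the *mass* of row $u$.

**Definition 5 (Relaxed alignments).** For $\mathcal A\subseteq[n]^2$, let $\mathcal K(\mathcal A)$ be the set of $M$ such that:

1. $M\succeq xx^\top$, and all entries of $M$ are nonnegative;
2. $M_{zz'}=0$ whenever $z\ne z'$ share a row or a column;
3. $x$ vanishes outside $\mathcal A$, and sums to at most one over each row and each column.

The score of $M$ is $s(M)=\sum_{z,z'}w(z,z')M_{zz'}$.

The set $\mathcal K(\mathcal A)$ is convex. For each alignment $\pi\subseteq\mathcal A$, it contains $M_\pi=\mathbf 1_\pi\mathbf 1_\pi^\top$, and $s(M_\pi)=s(\pi)$.

Inside the linear space given by condition 2 and the support, $\mathcal K(\mathcal A)$ contains a ball of radius $n^{-O(1)}$. Its center has diagonal entries $n^{-4}$ and all other permitted entries $n^{-8}$. Hence the ellipsoid method finds, in polynomial time, a feasible point whose objective is within $1$ of the optimum. This is what we mean by solving a program.

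Our main lemma says that a solution built from sparse pieces cannot have a large score unless it puts substantial mass on individual pairs.

**Lemma 1 (Johnson-type inequality).** *There is an absolute constant $C_1$ such that the following holds. Let $A$ be a random weighted graph, and let $n^{-1/10}\le\delta\le1/2$. With probability $1-o(1)$, we have $\|A\|\le C_0\sqrt n$, and $A$ has the following property.*

*Let $M$ be the average of finitely many matrices $M_t\in\mathcal K(\mathcal A_t)$, where the sets $\mathcal A_t$ are arbitrary subject to $|\mathcal A_t|\le\delta n^2$. If all diagonal entries of $M$ are at most $\eta$, then for every weighted graph $B$,*
$$|s(M)|\le n^2\sqrt{\eta+C_1\delta^{1/11}} .$$

The proof is in Appendix A.1. It is essential that the bound contains no logarithm of $n$.

We obtain sparse supports from seeds. Given parameters $\beta$ and $\delta$, put
$$K=\lceil32\beta^{-2}\log(1/\delta)\rceil .$$
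For a tuple of pairs $\mathbf z=(z_1,\dots,z_K)$, say that a pair $z$ *passes* if $K^{-1}\sum_jw(z,z_j)\ge\beta$. Let $\mathcal A_{\mathbf z}$ be the set of passing pairs whose row contains at most $\delta n$ passing pairs. By construction, $|\mathcal A_{\mathbf z}|\le\delta n^2$. There are $n^{2K}$ tuples.

**Lemma 2 (Seeds).** *Let $n^{-1/10}\le\delta\le\beta\le1/2$. Let $\pi$ be an alignment with domain $S$ such that $|\pi|\ge\delta n$ and $\|A[S]\|\le C_0\sqrt n$. If $d_\pi(z)\ge2\beta|\pi|$ for all $z\in\pi$, then some tuple $\mathbf z$ satisfies $|\pi\setminus\mathcal A_{\mathbf z}|\le\delta|\pi|$.*

This deterministic statement is proved in Appendix A.2.

## 3 Alignment with an arbitrary graph

### 3.1 List decoding

*Proof of Theorem 2.* Set
$$\tau=\rho\theta^2/4,\qquad\eta=\tau^2/32,\qquad\beta=\rho/8,\qquad\delta=(\theta\rho/2)^{C_2}.$$
Choose the absolute constant $C_2$ so that $\delta\le\theta\rho/8$ and $C_1\delta^{1/11}\le\tau^2/16$. For small $c$ we have $\delta\ge n^{-1/10}$. Assume that $A$ satisfies the conclusion of Lemma 1.

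Start with $\mathcal L=\emptyset$ and repeat the following round.

1. For every tuple $\mathbf z$, maximize $s(M)$ over $\mathcal K(\mathcal A_{\mathbf z}\setminus\mathcal L)$.
2. If none of the solutions found has score at least $\tau n^2/2$, stop.
3. Otherwise select one that does, and add to $\mathcal L$ all pairs with $x_z\ge\eta$.

**Number of rounds.** Suppose that $T=\lceil1/\eta\rceil$ solutions have been selected, and let $M$ be their average. A pair has mass at least $\eta$ in at most one of them, because it is excluded from all later ones. So the diagonal entries of $M$ are at most $\eta+1/T\le2\eta$. Lemma 1 gives
$$\frac{\tau n^2}2\le s(M)\le n^2\sqrt{2\eta+C_1\delta^{1/11}}\le\frac{\tau n^2}{\sqrt8},$$
a contradiction.

Thus at most $1/\eta$ solutions are selected. Each adds at most $1/\eta$ pairs to any row or column, so $\mathcal L$ has width at most $\eta^{-2}$. The running time is $n^{O(K)}$, and $K=O(\rho^{-2}\log(2/(\theta\rho)))$.

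**Correctness.** Suppose that $\pi$ avoids the final set $\mathcal L$, with $|\pi|\ge\theta n$ and $s(\pi)\ge\rho|\pi|^2$. Repeatedly delete a pair whose degree $d$ in the current alignment is less than $\rho|\pi|/4$. Each deletion lowers the score by less than $\rho|\pi|/2$. The remaining alignment $\pi_0$ therefore satisfies
$$s(\pi_0)\ge\rho|\pi|^2/2,\qquad d_{\pi_0}(z)\ge2\beta|\pi_0|\quad(z\in\pi_0).$$
Since $s(\pi_0)\le|\pi_0|^2$, we also have $|\pi_0|\ge\delta n$. By Lemma 2, some $\mathcal A_{\mathbf z}$ contains all but $\delta|\pi_0|$ pairs of $\pi_0$. Hence
$$s(\pi_0\cap\mathcal A_{\mathbf z})\ge\rho|\pi|^2/2-2\delta|\pi|^2\ge\tau n^2 .$$
This alignment is feasible for one of the programs in the last round, so the algorithm would not have stopped.

We have shown $s(\pi)<\rho|\pi|^2$. Run the same procedure with $-B$ in place of $B$, and return the union of the two sets. ∎

**Remark 2.** Correctness used only the bound on $\|A\|$, which can be checked. The randomness of $A$ is otherwise needed only to bound the number of rounds. Whenever the norm bound holds and the loop stops, the conclusion about alignments avoiding $\mathcal L$ is certified, regardless of how $A$ was generated.

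### 3.2 The approximation scheme

Once $\mathcal L$ is known, guessing a seed costs a factor $(1/\varepsilon)^{O(1)}$ rather than a power of $n$. We can then afford the logarithmic number of seeds used in [AFK02]. We also need a version of their rounding procedure, proved in Appendix A.3.

**Lemma 3 (Rounding).** *Let $x\ge0$ have row and column sums at most one and total sum $m$. Consider at most $n^3$ linear forms with coefficients in $[-1,1]$. In randomized polynomial time, with probability $1-o(1)$, one can find $\pi\in\mathcal S_{n,m}$ such that each form takes values at $\mathbf 1_\pi$ and at $x$ that differ by at most $n^{4/5}$.*

*Proof of Theorem 1.* We achieve error $12\varepsilon n^2$, which suffices after rescaling $\varepsilon$. Apply Theorem 2 with $\theta=\rho=\varepsilon$. Alignments with fewer than $\varepsilon n$ pairs have score at most $\varepsilon^2n^2$ in absolute value. Therefore $|\mathcal L|\le\varepsilon^{-C}n$, and
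$$|s(\pi)|\le\varepsilon n^2\quad\text{whenever }\pi\cap\mathcal L=\emptyset.\tag{1}$$
Let $\pi^\circ$ maximize the score over $\mathcal S_{n,m}$, and put $\pi_1=\pi^\circ\cap\mathcal L$.

**Estimating the degrees.** We seek $h:[n]^2\to[-n,n]$ with
$$|h(z)-d_{\pi_1}(z)|\le\varepsilon n\quad\text{for all }z.\tag{2}$$
If $|\pi_1|\le\varepsilon n$, then $h=0$ works, and we always try it.

Otherwise, try every value of $|\pi_1|$. Draw $\ell=\lceil8\varepsilon^{-2}\log n\rceil$ independent uniform pairs $z_j\in\mathcal L$, and set
$$h(z)=\frac{|\pi_1|}{\ell}\sum_jw(z,z_j).$$
With probability at least $\varepsilon^{(C+1)\ell}$, all the $z_j$ lie in $\pi_1$. Given this event, they are independent and uniform in $\pi_1$. Hoeffding's inequality then gives (2) with probability at least $1-2n^{-2}$.

**A linear program.** Let $c_z=1$ for $z\in\mathcal L$ and $c_z=2$ otherwise. Maximize $\Lambda(x)=\sum_zc_zh(z)x_z$ over vectors $x$ as in Lemma 3, subject to
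$$\Big|\sum_{z'\in\mathcal L}w(z,z')x_{z'}-h(z)\Big|\le\varepsilon n\quad\text{for all }z.\tag{3}$$
If (2) holds, then $\mathbf 1_{\pi^\circ}$ is feasible. Every alignment satisfies the identity
$$s(\pi)=\sum_{z\in\pi}c_z\,d_{\pi\cap\mathcal L}(z)+s(\pi\setminus\mathcal L).$$
Together with (1), this shows that $|s(\pi)-\Lambda(\mathbf 1_\pi)|\le5\varepsilon n^2$ whenever $\mathbf 1_\pi$ satisfies (3) with $2\varepsilon n$ on the right.

Round an optimal $x$ by Lemma 3, using the forms in (3) and the form $\Lambda/(2n)$. Since $n^{4/5}\le\varepsilon n$, the result $\hat\pi$ satisfies
$$s(\hat\pi)\ge\Lambda(\mathbf 1_{\hat\pi})-5\varepsilon n^2\ge\Lambda(x)-7\varepsilon n^2\ge\Lambda(\mathbf 1_{\pi^\circ})-7\varepsilon n^2\ge s(\pi^\circ)-12\varepsilon n^2 .$$

Repeat the whole trial $n\varepsilon^{-(C+1)\ell}=n^{O(\varepsilon^{-2}\log(1/\varepsilon))}$ times, and return the alignment of highest score. ∎

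## 4 Partially correlated graphs

In this section, $A$ and $B$ are the adjacency matrices of $G_1$ and $G_2$ minus $p$ off the diagonal. Put $\bar\rho=\rho p(1-p)$. This is the mean of $w(z,z')$ for distinct $z,z'\in\pi^*$. The following facts are proved in Appendix A.4.

**Lemma 4.** *Suppose $m\ge C\rho^{-2}\log n$. With probability $1-o(1)$, statements (a) and (b) hold under Definitions 3 and 4, and statement (c) holds under Definition 3.*

*(a) $d_{\pi^*}(z)\ge0.9\bar\rho m$ for every $z\in\pi^*$.*

*(b) The matrix indexed by $\pi^*$, with zero diagonal and off-diagonal entries $w(z,z')-\bar\rho$, has norm at most $C_0\sqrt n$.*

*(c) $d_{\pi^*}(z)\le0.1\bar\rho m$ for every $z\notin\pi^*$.*

### 4.1 Exact recovery

*Proof of Theorem 3.* Taking signs turns the Gaussian model into the Erdős–Rényi model with $p=1/2$ and correlation $\frac2\pi\arcsin\rho\ge2\rho/\pi$. If the correlation equals one, we first resample each edge indicator of $G_2$ with probability $1/2$. So it suffices to treat the Erdős–Rényi model with $\rho<1$.

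**Finding a list.** We construct $\mathcal L$ such that
$$|\pi^*\setminus\mathcal L|\le0.1\bar\rho m,\qquad|\mathcal L|\le(2/(\theta\rho))^Cm.\tag{4}$$
If $\theta\rho<n^{-c}$, take $\mathcal L=[n]^2$.

Otherwise, apply Theorem 2 with parameters $0.1\bar\rho\theta$ and $\bar\rho/2$. By Lemma 4(b), every $\pi\subseteq\pi^*$ with $|\pi|\ge0.1\bar\rho m$ has
$$s(\pi)\ge\bar\rho|\pi|(|\pi|-1)-C_0\sqrt n\,|\pi|\ge\bar\rho|\pi|^2/2,$$
provided $c$ is small. Such a $\pi$ cannot avoid $\mathcal L$, which gives (4).

**Completing the alignment.** Put $\pi_1=\pi^*\cap\mathcal L$. By (4) and Lemma 4, the ratio $d_{\pi_1}(z)/|\pi_1|$ is at least $0.8\bar\rho$ for $z\in\pi^*$, and at most $0.25\bar\rho$ for all other pairs.

Draw $\ell=\lceil200\bar\rho^{-2}\log n\rceil$ independent uniform pairs $z_j\in\mathcal L$, and form the set
$$\Big\{z\in[n]^2:\ \ell^{-1}\sum_jw(z,z_j)\ge\bar\rho/2\Big\}.$$
All the $z_j$ lie in $\pi_1$ with probability at least $(\theta\rho/2)^{C\ell}$. Given this event, Hoeffding's inequality shows that the set equals $\pi^*$ with probability $1-o(1)$. After $n^{O(\rho^{-2}\log(2/(\theta\rho)))}$ repetitions, $\pi^*$ appears among the sets with probability $1-o(1)$.

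Among the sets that belong to $\mathcal S_{n,m}$, return the one with the most common edges. By Lemma 7, this is $\pi^*$ with probability $1-o(1)$. ∎

### 4.2 Adversarial surroundings

Now only $A[S^*]$ is random, and the algorithm does not know $S^*$. A relaxed solution could earn its whole score in the adversarial part. We prevent this in two ways. We require the correlation to be spread evenly over the rows that a solution uses. We also limit the total mass that any row may receive, which eventually forces mass onto $S^*$.

*Proof of Theorem 4.* Define an $n\times n$ matrix $\Gamma(M)$ with zero diagonal by
$$\Gamma(M)_{uv}=\sum_{a,b}(A_{uv}B_{ab}-\bar\rho)\,M_{(u,a),(v,b)}\qquad(u\ne v).$$
Let $\mathcal K'(\mathcal A)$ consist of those $M\in\mathcal K(\mathcal A)$ with $\|\Gamma(M)\|\le C_0\sqrt n$. This set is convex and contains a ball around the same center as before. By Lemma 4(b), it contains $M_\pi$ for every $\pi\subseteq\pi^*\cap\mathcal A$.

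Set
$$\tau=\bar\rho\,(\varepsilon^2\theta^2/32)^2,\qquad L=\lceil32/\tau^2\rceil,\qquad\beta=\bar\rho/4,\qquad\delta=(\varepsilon\theta\rho)^{C_2}.$$
Choose $C_2=C_2(p)$ so that $\delta\le\min(\beta,\varepsilon\theta/4)$ and $C_1\delta^{1/11}\le\tau^2/16$. For small $c$, we have $\delta\ge n^{-1/10}$ and $\tau\ge n^{-1/4}$, and Lemma 4 applies.

Let $A'$ be $A$ with all entries outside $S^*\times S^*$ set to zero. It is a random weighted graph that the adversary does not affect. Assume that it satisfies the conclusion of Lemma 1.

The *load* of a row is its total mass in the solutions selected so far. A row is *active* if its load is less than $L$. Start with $\mathcal L=\emptyset$ and repeat the following round.

1. For every tuple $\mathbf z$, let $\mathcal A'_{\mathbf z}$ be the set of pairs of $\mathcal A_{\mathbf z}\setminus\mathcal L$ in active rows. Maximize $\sum_zx_z$ over $\mathcal K'(\mathcal A'_{\mathbf z})$.
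2. If none of the solutions found has total mass at least $\varepsilon m/8$, stop.
3. Otherwise select one that does, update the loads, and add to $\mathcal L$ all pairs with $x_z\ge1/L$.

No load exceeds $L+1$. So the number $T$ of selected solutions satisfies
$$T\le\frac{8(L+1)n}{\varepsilon m}\le\frac{16L}{\varepsilon\theta}.\tag{5}$$
The width of $\mathcal L$ is at most $TL$, and the running time is $n^{O(K)}$, as required.

Suppose that $|\pi^*\setminus\mathcal L|>\varepsilon m$ at the end. By Lemmas 2 and 4(a), some tuple $\mathbf z$ satisfies $|\pi^*\setminus\mathcal A_{\mathbf z}|\le\varepsilon m/4$. Since the algorithm stopped, $|\pi^*\cap\mathcal A'_{\mathbf z}|\le\varepsilon m/4$. Hence at least $\varepsilon m/2$ rows of $S^*$ are inactive. In particular, $T\ge L$.

Let $M$ be the average of the selected solutions. As in Section 3.1, its diagonal entries are at most $1/L+1/T\le2/L$. By (5), its mass on $S^*$ is
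$$\mu=\sum_{u\in S^*}r_u\ge\frac{\varepsilon m}{2}\cdot\frac LT\ge\frac{\varepsilon^2\theta^2n}{32}.$$

Let $s'(M)$ be the score of $M$ with respect to $A'$ and $B$. Since $M\succeq xx^\top$, the entries of $M$ with both rows in $S^*$ sum to at least $\mu^2$. Those with equal rows contribute $\mu\le n$. Therefore
$$s'(M)\ge\mathbf 1_{S^*}^\top\Gamma(M)\mathbf 1_{S^*}+\bar\rho(\mu^2-n)\ge\tau n^2-n-C_0n^{3/2}\ge\tau n^2/2 .$$
On the other hand, Lemma 1 applied to $A'$ gives
$$s'(M)\le n^2\sqrt{2/L+C_1\delta^{1/11}}\le\tau n^2/\sqrt8 .$$
This contradiction completes the proof. ∎

## 5 Discussion and future directions

For dense graphs, efficient alignment does not require a noise model. Randomness of one graph suffices for an approximation scheme, and randomness of the common part suffices for list recovery. Several questions remain.

- *Sparse graphs.* Our results do not cover $p=n^{-\Omega(1)}$ with error of order $\varepsilon n^2p$. Such a graph has too little entropy for the net argument in Lemma 1 at constant $\delta$, and few vertices are adjacent to a seed.
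- *Lower bounds.* Apart from Remark 1, we do not show that the exponent $\rho^{-2}\log(2/(\theta\rho))$ is necessary.
- *List size.* We have not optimized the exponent in the width of $\mathcal L$.
- *Explicit graphs.* It would be useful to find a checkable condition on $A$ that implies Lemma 1.

## A Proof of Lemmas

### A.1 Proof of Lemma 1

For $M\in\mathcal K(\mathcal A)$, let $X$ be a centered Gaussian $n\times n$ matrix whose entries have covariance $M$. It is supported on $\mathcal A$. Conditions 2 and 3 of Definition 5 give
$$\mathbb E\,XX^\top\preceq I,\qquad\mathbb E\,X^\top X\preceq I.\tag{6}$$
Each row sum of $X$ has variance at most one, so
$$\sum_{z,z'}M_{zz'}\le n^2.\tag{7}$$
Put $M[A]=\mathbb E\,X^\top AX$. This matrix is linear in $M$, and $s(M)=\langle M[A],B\rangle$.

Let $R=\delta^{-1/11}$. By (7), the inequality in the lemma is trivial when $R$ is bounded, provided $C_1$ is large. So we assume that $R$ exceeds a large absolute constant.

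We will show that, with probability $1-o(1)$,
$$\langle M[A],M'[A]\rangle\le\langle M,M'\rangle+C_1n^2/R\tag{8}$$
for all $M\in\mathcal K(\mathcal A)$ and $M'\in\mathcal K(\mathcal A')$ with $|\mathcal A|,|\mathcal A'|\le\delta n^2$.

This implies the lemma. By bilinearity, (8) extends to averages. If $M$ is such an average with diagonal at most $\eta$, all its entries lie in $[0,\eta]$. Then (7) gives $\|M\|_F^2\le\eta n^2$. Since $\|B\|_F\le n$,
$$|s(M)|\le n\,\|M[A]\|_F\le n^2\sqrt{\eta+C_1/R}.$$

**Step 1: a centered quadratic form.** Let $\sigma_{uv}^2\le1$ be the variance of $A_{uv}$. For a fixed matrix $Y$, the expectation of $\operatorname{tr}(Y^\top AYA)$ over $A$ is
$$g(Y)=\sum_{u\ne v}\sigma_{uv}^2\,(Y_{uu}Y_{vv}+Y_{uv}Y_{vu}).$$
Define $q(Y)=\operatorname{tr}(Y^\top AYA)-g(Y)$. By Lemma 6, we may work on the event $\|A\|\le C_0\sqrt n$. On this event, $q$ is a quadratic form in $Y$ of norm $O(n)$. Thus
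$$|q(Y)-q(Z)|\le Cn\,\|Y-Z\|_F\,(\|Y\|_F+\|Z\|_F).\tag{9}$$

**Step 2: a uniform bound.** Let $\psi(X)$ be obtained from $X$ by replacing each singular value $t$ with $\min(t,R)$. This is the Euclidean projection onto the convex set $\{\|X\|\le R\}$, so $\psi$ is $1$-Lipschitz in Frobenius norm.

Let $\mathcal T$ be the set of matrices with at most $\delta n^2$ nonzero entries and Frobenius norm at most $R\sqrt n$. We claim that, with probability $1-o(1)$,
$$\big|q\big(\psi(X)\psi(X')^\top\big)\big|\le Cn^2/R\qquad\text{for all }X,X'\in\mathcal T.\tag{10}$$

Fix $X,X'$, and put $Z=\psi(X)\psi(X')^\top$. Then $\|Z\|\le R^2$ and $\|Z\|_F\le R^2\sqrt n$. As a function of the independent entries of $A$, the trace $\operatorname{tr}(Z^\top AZA)$ is a quadratic form. Its matrix is twice a compression of $Z\otimes Z$. That matrix has operator norm at most $2R^4$ and Frobenius norm at most $2R^4n$. Lemma 5 gives
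$$\mathbb P\big(|q(Z)|>n^2/R\big)\le2\exp(-cn^2R^{-10}).$$

Choosing a support and then using a volume bound, we find a $(\sqrt n/R^4)$-net of $\mathcal T$ in Frobenius norm of size at most
$$(e/\delta)^{\delta n^2}(3R^5)^{\delta n^2}\le\exp(Cn^2R^{-11}\log R).$$
Since $R$ is large and $R\le n^{1/110}$, a union bound over pairs of net points succeeds with probability $1-o(1)$.

Moving $X$ and $X'$ to their nearest net points changes $Z$ by at most $2\sqrt n/R^3$ in Frobenius norm. By (9), it changes $q(Z)$ by $O(n^2/R)$. This proves (10).

**Step 3: Gaussian truncation.** Fix $A$ satisfying (9) and (10). Let $X$ and $X'$ be independent Gaussian matrices with covariances $M$ and $M'$. From now on, expectations are over $X$ and $X'$ only.

Wick's formula writes $\mathbb E\|X\|_4^4$ as a sum of three terms. Two are $\operatorname{tr}(\mathbb EX^\top X)^2$ and $\operatorname{tr}(\mathbb EXX^\top)^2$. The third is $\mathbb E\operatorname{tr}(X^\top X_1X^\top X_1)$, where $X_1$ is an independent copy of $X$, and it is at most $\mathbb E\|X^\top X_1\|_F^2$. By (6), each term is at most $n$. Hence $\mathbb E\|X\|_4^4\le3n$.

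Put $\tilde X=\psi(X)$ if $\|X\|_F\le R\sqrt n$, and $\tilde X=0$ otherwise. In both cases,
$$\tilde X\in\psi(\mathcal T),\qquad\tilde X^\top\tilde X\preceq X^\top X,\qquad\|X-\tilde X\|_F^2\le\|X\|_4^4/R^2 .$$
For the last inequality, use $(t-R)_+\le t^2/R$ in the first case and $\|X\|_F^4\le n\|X\|_4^4$ in the second. Define $\tilde X'$ in the same way.

Let $Y=XX'^\top$ and $Z=\tilde X\tilde X'^\top$. For independent random matrices $U$ and $V$,
$$\mathbb E\|UV^\top\|_F^2=\operatorname{tr}\big(\mathbb EU^\top U\cdot\mathbb EV^\top V\big).$$
Apply this identity to $Y$, to $Z$, and to both terms of
$$Y-Z=(X-\tilde X)X'^\top+\tilde X(X'-\tilde X')^\top .$$
Using (6), we obtain
$$\mathbb E\|Y\|_F^2\le n,\qquad\mathbb E\|Z\|_F^2\le n,\qquad\mathbb E\|Y-Z\|_F^2\le12n/R^2 .$$
Now (9), (10) and the Cauchy–Schwarz inequality give $\mathbb E|q(Y)|\le Cn^2/R$.

**Step 4: conclusion.** By independence and cyclicity of the trace,
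$$\langle M[A],M'[A]\rangle=\mathbb E\operatorname{tr}(Y^\top AYA)=\mathbb Eq(Y)+\mathbb Eg(Y).$$
Moreover,
$$\mathbb E\,Y_{uu}Y_{vv}=\sum_{a,b}M_{(u,a),(v,b)}M'_{(u,a),(v,b)},$$
and every term of this sum is nonnegative. Therefore
$$\mathbb Eg(Y)\le\langle M,M'\rangle+\mathbb E\|Y\|_F^2\le\langle M,M'\rangle+n.$$
This proves (8). ∎

### A.2 Proof of Lemma 2

Draw $z_1,\dots,z_K$ independently and uniformly from $\pi$. By Hoeffding's inequality, each $z\in\pi$ fails to pass with probability at most $e^{-K\beta^2/2}\le\delta^4$. A pair with $d_\pi(z)\le\beta|\pi|/2$ passes with probability at most $e^{-K\beta^2/8}\le\delta^4$.

The matrix with entries $d_\pi((u,a))$, for $u\in S$ and $a\in[n]$, is the product of $A[S]$ and a $|\pi|\times n$ matrix with entries in $[-1,1]$. Its squared Frobenius norm is thus at most $C_0^2n^2|\pi|$. Consequently, the number of pairs with row in $S$ and $d_\pi(z)>\beta|\pi|/2$ is at most
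$$\frac{4C_0^2n^2}{\beta^2|\pi|}\le\frac{4C_0^2n}{\delta^3}\le\delta^4|\pi|n .$$
The last step uses $\delta^7|\pi|\ge\delta^8n\ge n^{1/5}$.

The expected number of passing pairs with row in $S$ is therefore at most $2\delta^4|\pi|n$. So the expected number of rows in $S$ with more than $\delta n$ passing pairs is at most $2\delta^3|\pi|$. Altogether,
$$\mathbb E|\pi\setminus\mathcal A_{\mathbf z}|\le(\delta^4+2\delta^3)|\pi|\le\delta|\pi| .\qquad∎$$

### A.3 Proof of Lemma 3

Add the sum of all coordinates to the list of forms. The constraints on $x$ define a network flow polytope whose vertices are the alignments of size $m$. We can therefore write $x$ as a convex combination of such alignments in polynomial time.

Sample $2^j\in[n,2n)$ alignments independently from this combination. By Hoeffding's inequality, with probability $1-o(1)$, the sample average of each form is within $O(\sqrt{n\log n})$ of its value at $x$.

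Two alignments can be merged as follows. Their symmetric difference is a union of paths and cycles. Delete $O(\sqrt n)$ pairs so that each component has at most $\sqrt n$ pairs. In each component, independently and with equal probabilities, keep the pairs of the first alignment or those of the second. Keep all common pairs. The result is an alignment.

The squared component sizes sum to at most $2n^{3/2}$. By Hoeffding's inequality, a given form differs from its average over the two alignments by $O(n^{3/4}\sqrt{\log n})$, except with probability $n^{-10}$.

Merge the samples along a binary tree of depth $j$. With probability $1-o(1)$, the final error in every form is $O(n^{3/4}\log^{3/2}n)$. Adding or deleting that many pairs makes the size exactly $m$, and keeps all errors below $n^{4/5}$. ∎

### A.4 Proof of Lemma 4

For distinct $z,z'\in\pi^*$, the variables $w(z,z')$ are independent over unordered pairs, are bounded by one, and have mean $\bar\rho$. They depend only on the common part. Hoeffding's inequality and a union bound give (a). Lemma 6, after padding with zeros, gives (b).

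For (c), let $z=(u,a)\notin\pi^*$. Then
$$d_{\pi^*}(z)=\sum_{v\in S^*}A_{uv}B_{a\pi^*(v)} .$$
The terms with $v=u$ or $\pi^*(v)=a$ vanish. All factors in the remaining terms are mutually independent and centered, because $\pi^*$ does not map $u$ to $a$. Hoeffding's inequality and a union bound over the $n^2$ pairs give (c). ∎

## B Auxiliary results

**Lemma 5 (Hanson–Wright inequality [RV13, Theorem 1.1]).** *Let $\xi$ have independent centered coordinates bounded by one. For every matrix $H$ and every $t>0$,*
$$\mathbb P\big(|\xi^\top H\xi-\mathbb E\,\xi^\top H\xi|>t\big)\le2\exp\!\Big(-c\min\Big\{\frac{t^2}{\|H\|_F^2},\frac t{\|H\|}\Big\}\Big).$$

**Lemma 6 ([Ver18, Corollary 4.4.8]).** *There is an absolute constant $C_0$ such that the following holds. A symmetric $n\times n$ matrix whose entries on and above the diagonal are independent, centered and bounded by two has norm at most $C_0\sqrt n$ with probability at least $1-4e^{-n}$.*

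**Lemma 7 ([HSY24, Proposition 2], for fixed $p$).** *In the model of Definition 3, fix $p\in(0,1/2]$ and let $0<\rho<1$. If $m\ge C(p)\rho^{-2}\log n$, then with probability at least $1-\frac1{m-1}-\frac1{n-1}$, the alignment $\pi^*$ is the only maximizer of the number of common edges over $\mathcal S_{n,m}$.*

The condition in [HSY24] is
$$m\gtrsim\frac{\log n}{p^2\phi(\gamma)}\vee\frac{\log(1/(p^2\gamma))}{p^2\gamma},$$
where $\gamma=\rho(1-p)/p$ and $\phi(\gamma)=(1+\gamma)\log(1+\gamma)-\gamma$. For fixed $p$, both terms are $O(\rho^{-2}\log n)$.
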